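\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ss}{\mathbb S}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\SN}{\mathfrak S_N}
\newcommand{\tW}{\widetilde W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}

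\begin{document}

\title{Extremal weights and skein modules of circle bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the dimension of the generic $\GL_N$ skein module of $\Sigma_g\times\Ss^1$ for all $N$ and all $g\geq 1$. It is the value at $1$ of the polynomial that counts $g$-tuples of $N\times N$ matrices over a finite field up to simultaneous conjugation. A similar formula holds for every oriented circle bundle over $\Sigma_g$. The proof splits strands into weight spaces by wrapping them around the fibre, and then lets a region of extremal weight spread over the surface.
\end{abstract}

\maketitle

\section{Introduction}
A reductive group $G$ assigns a skein module to every oriented $3$-manifold. Gunningham, Jordan and Safronov proved that this vector space is finite-dimensional if the manifold is closed and the quantum parameter is generic \cite{GJS}. Their proof does not give the dimension. The first manifolds on which to test a topological field theory are the products $\Sigma_g\times\Ss^1$, where $\Sigma_g$ is the closed oriented surface of genus $g$. For $g\ge1$ the dimension has been computed in two directions:
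\begin{itemize}
\item for $G=\SL_2$ and any genus it is $2^{2g+1}+2g-1$, by work of Gilmer--Masbaum \cite{GM} and Detcherry--Wolff \cite{DW};
\item for genus one and $G=\GL_N$ it is the number of partitions of $N$, by work of Gunningham--Jordan--Vazirani \cite{GJV2}, who also treat $\SL_N$.
\end{itemize}
We solve the problem for $\GL_N$ in arbitrary rank and genus.

The answer involves a family of polynomials from the theory of quivers. The number of absolutely indecomposable $g$-tuples of $n\times n$ matrices over the field with $v$ elements, up to simultaneous conjugation, is a polynomial $A_{g,n}(v)$, the \emph{Kac polynomial} of the quiver with one vertex and $g$ loops \cite{Kac}. The first values at $v=1$ are
\[
A_{g,1}(1)=1,\qquad A_{g,2}(1)=g,\qquad A_{g,3}(1)=2g^2-g .
\]

\subsection{Main results}
Fix a transcendental number $q\in\C$ and write $\Sk_N(M)$ for the $\GL_N$ skein module of $M$ at $q$. Let $M_{g,e}$ be the oriented circle bundle over $\Sigma_g$ with Euler number $e$, so that $M_{g,0}=\Sigma_g\times\Ss^1$.

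\begin{theorem}\label{thm:main}
For all $g\geq 1$ we have
\[
1+\sum_{N\geq 1}\dim\Sk_N(M_{g,e})\,s^N=
\begin{cases}
\prod_{n\geq1}(1-s^n)^{-A_{g,n}(1)} & \text{if } e=0,\\[3pt]
\prod_{n\geq1}(1-s^n)^{-|e|\,n\,A_{g,n}(1)} & \text{if } e\neq0.
\end{cases}
\]
\end{theorem}

For example, $\Sk_2(\Sigma_g\times\Ss^1)$ has dimension $g+1$ and $\Sk_3(\Sigma_g\times\Ss^1)$ has dimension $2g^2+1$. In genus two the dimensions for $N=1,2,3,4$ are $1,3,9,34$. Since $A_{1,n}(v)=v$, genus one gives the partition numbers. The conjugacy classes of all $g$-tuples of matrices are counted by the plethystic exponential $\Exp(\sum_n A_{g,n}(v)s^n)$, which explains the formulation in the abstract. We do not treat $\SL_N$ or groups of other types.

\subsection{Dimensions of skein modules}
Mapping tori of the $2$-torus, which include the manifolds $M_{1,e}$, are treated in \cite{Kin} for $\SL_2$ and in \cite{BJVV} for $\GL_N$. The recent account in \cite{GS} records no computation over a base of genus $g\geq2$ for a group other than $\SL_2$, and we know of none. Pei \cite{Pei} has proposed a way to find such dimensions from supersymmetric gauge theory.

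Gunningham and Safronov \cite{GS} identify a \emph{completed} version of the skein module with a Donaldson--Thomas cohomology group, and the Donaldson--Thomas theory of circle bundles is studied by Kinjo \cite{Kj}. In general the completed module gives only a lower bound for the dimension of the skein module. Theorem~\ref{thm:main} concerns the skein module itself, and its proof uses none of these results. The appearance of $A_{g,n}(1)$ fits that picture, since this number is also the middle Betti number of the twisted $\GL_n$ character variety of $\Sigma_g$ \cite{HRV,Mel}.

\subsection{Annular diagrams and extremal weights}
Our starting point is an idea of Queffelec and Wedrich \cite{QW}. They prescribe the value of the essential circle in the affine Temperley--Lieb category. The morphism that wraps a strand around the annulus then separates the weight spaces of that strand, and the extremal weight spaces are the ones on which all caps and cups vanish.

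A link in $\Sigma_g\times\Ss^1$ can be drawn on $\Sigma_g$ with dots that stand for such wraps. We prescribe the values of the essential circles in every region of the diagram. The strands then split into weight spaces, and the values change by a weight across each strand. The key step, Lemma~\ref{lem:spread}, says that a region with an extremal label can be expanded to the whole surface, modulo diagrams with higher labels. This leaves one family of generators for each partition of $N$. The genus survives only as the order of certain poles, and counting polar parts produces the Kac polynomials.

Several other ideas are borrowed. The decomposition by eigenvalues of dots is the one by which Brundan, Savage and Webster pass from Heisenberg to Kac--Moody categorification \cite{BSW}. The proof of Lemma~\ref{lem:spread} carries the usual highest weight argument for categorified quantum groups \cite{KL,Rou} over to a surface. The lower bound for $e=0$ extends the evaluation at roots of unity of \cite{GM}. The algebras $R_\lambda$ of Section~\ref{sec:polar} are zonotopal algebras \cite{PS,HR}, and their role in the Donaldson--Thomas theory of symmetric quivers is known from \cite{Efi,KT}.

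\section{Annular diagrams on a surface}

Throughout, $g\geq1$ and $N$ are fixed, $\Sigma=\Sigma_g$ has a base point $*$, and $Q=q^2$.

\subsection{Dotted diagrams}
The $\GL_N$ skein module is spanned by framed oriented tangles, modulo the following relations \cite[Theorem 1.3]{Bru}. A positive crossing minus a negative crossing is $q-q^{-1}$ times their smoothing, a positive curl is $q^N$, a trivial circle is the quantum integer $[N]$, and the antisymmetrizer on $N+1$ strands is zero.

Let $F$ be an oriented surface. We draw tangles in $F\times\Ss^1$ as diagrams on $F$, where a dot $X^{\pm1}$ marks a place at which a strand wraps once around the fibre. Isotopy is generated by the framed Reidemeister moves, cancellation of inverse dots, and moving a dot through a crossing while switching that crossing, cf.~\cite{DM}. In particular, \emph{a dot passes through a crossing up to a multiple of a dotted smoothing}. The \emph{edges} of a diagram are the components of the complement of its crossings, and its \emph{regions} are the components of its complement in $F$.

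We use the following known facts.
\begin{itemize}
\item[(F1)] The algebra $Z$ of closed diagrams in a disc is the representation ring of $\GL_N$. It is generated by dotted circles, even before the antisymmetrizer relation is imposed \cite{Tur1}.
\item[(F2)] The endomorphism algebra $B$ of one strand in a disc is generated by $X^{\pm1}$ over the copy of $Z$ on either side of the strand \cite{Mor}. The dot $X$ satisfies a monic polynomial of degree $N$ over $Z$ with invertible constant term \cite{GPS}.
\item[(F3)] The skein algebra $\cA$ of the $2$-torus is generated by the four curves $(\pm1,0)$ and $(0,\pm1)$. The commutator of two curves that meet once is $\pm(q-q^{-1})$ times their oriented resolution \cite{MS}. The algebra $\cA$ is isomorphic to the $\SN$-invariants in a quantum torus of rank $2N$ \cite{GJV1}, and so it is simple \cite{Mon}.
\item[(F4)] In the skein category of the $2$-torus, every identity morphism is a sum of morphisms that factor through the empty object \cite[Theorem 1.5]{GJV2}. By the gluing theorem \cite[Theorem 2.5]{GJS}, gluing two $3$-manifolds along a torus therefore corresponds to tensoring their skein modules over $\cA$.
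\end{itemize}

\subsection{State sums}
For a tuple $t=(t_1,\dots,t_N)$ of nonzero elements of a field, let $t^{(i)}$ be the result of multiplying $t_i$ by $Q$. We call $t$ \emph{regular} if its entries are distinct. Put
\[
\Delta(t)=\prod_{i<j}(t_i-t_j),\qquad d(t)=\Delta(t)\,(t_1\cdots t_N)^{(1-N)/2},
\]
where $t_i^{1/2}$ is multiplied by $q$ when $t_i$ is multiplied by $Q$.

A \emph{state} of a diagram assigns a tuple to each region, in such a way that an edge with $t$ on its right has some $t^{(i)}$ on its left. The \emph{value} of this edge is $t_i$. The \emph{weight} of a state is the product of the following factors. A region with tuple $t$ contributes $d(t)$ raised to its Euler characteristic. A dot $X$ contributes the value of its edge. At a crossing with both strands pointing up, let $m$ and $m'$ be the tuples below and above, and let $x$ and $y$ be the values of the lower right and lower left edges. A positive crossing contributes
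\begin{equation}\label{eq:crossing}
\frac{(q-q^{-1})\,y}{(y-x)\,d(m)}\quad\text{if } m'=m,\qquad\qquad
\frac{qx-q^{-1}y}{(x-y)\,d(m)}\quad\text{if } m'\neq m .
\end{equation}
For a negative crossing, replace $y$ by $x$ in the first numerator.

These are the weights of the trigonometric face model of type $A$ \cite{JMO}, arranged as in Turaev's shadow formula \cite{Tur2}. They describe, in seminormal bases, the action of dotted tangles on tensor products of generic Verma modules with the vector representation and its dual \cite{OR}. Consequently, if the $t_i$ are indeterminates, the sum of the weights of all states respects the skein relations. We call this the \emph{generic state sum}. On the disc it is the Harish-Chandra isomorphism
\[
Z\cong\C[t_1^{\pm1},\dots,t_N^{\pm1}]^{\SN}.
\]
We write $p(u)=\prod_i(u-t_i)\in Z[u]$.

\begin{example}
A counterclockwise circle decorated by a Laurent polynomial $h(X)$ equals
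\begin{equation}\label{eq:bubble}
\sum_i h(t_i)\frac{d(t^{(i)})}{d(t)}
=\frac{q^{-N}}{q-q^{-1}}\sum_i\Res_{u=t_i}\,h(u)\frac{p(Qu)}{p(u)}\frac{du}{u}.
\end{equation}
The generic state sum also maps $B$ onto $Z[t_1]$, which is free of rank $N$ over $Z$. By (F2) this is an isomorphism. Hence the copies $p_L$ and $p_R$ of $p$ on the two sides of a strand satisfy
\begin{equation}\label{eq:edge}
p_R(X)=0,\qquad (u-X)\,p_L(u)=(u-QX)\,p_R(u).
\end{equation}
\end{example}

We also need state sums at special tuples. Let $\Sk^\circ$ be the skein module of $(\Sigma\setminus\{*\})\times\Ss^1$. For a closed diagram $\Gamma$ in $\Sigma\setminus\{*\}$, let $\Phi_t(\Gamma)$ be the sum of the weights of those states in which \emph{all tuples are regular} and the region of $*$ has tuple $t$. This is symmetric in $t$ and is zero unless $t$ is regular. For regular $t$ we have $\Phi_t(\emptyset)=d(t)^{2-2g}$.

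\begin{lemma}\label{lem:restricted}
Work over a field of characteristic zero in which $q$ is transcendental or is a root of unity of odd order $\ell>N+1$. Then $\Phi_t$ respects the defining relations of $\Sk^\circ$. In the second case, the finite sum $\sum_{\nu\in(\Z/\ell)^N}\Phi_{Q^\nu t}$ respects those of $\Sk_N(\Sigma\times\Ss^1)$.
\end{lemma}

\begin{proof}
We first check that the factors \eqref{eq:crossing} have no pole when at most one of the four corners of the crossing is singular. If $x=y$, both side corners are singular. If $m=m'$ is singular, so are two corners. Finally, suppose that $m\neq m'$ and that only $m$ is singular. A pair of equal entries of $m$ must be separated on passing to either side corner. So the only such pair is $Qx=y$, and this simple zero of $d(m)$ is cancelled by the numerator.

Apart from the antisymmetrizer, each diagram in a defining relation has at most one interior region. That region is a disc, and it occupies at most one corner of each crossing. Specialize the generic identity so that the exterior tuples are regular. No term has a pole, and a term with a singular interior tuple $t'$ contains the factor $d(t')=0$. So the identity holds for regular states.

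The antisymmetrizer $\Pi$ now acts by an idempotent matrix on the regular paths of length $N+1$ from $t$ to $t'$. Let $\rho(t')$ be its rank. For a symmetric polynomial $f$ in the dots, the closure of $\Pi f$ in a disc evaluates to
\[
\sum_{t'}\rho(t')\,f(\text{edge values})\,d(t')/d(t).
\]
By (F1) this closure is a polynomial in dotted circles, whose values are specializations of their generic values. So the sum is zero. Entries in the same $Q^{\Z}$-coset cannot overtake each other along a regular path, so the multiset of edge values determines $t'$. Varying $f$ gives $\rho(t')=0$.

The last assertion holds because the sum over $\nu$ makes no reference to $*$.
\end{proof}

\subsection{Link with difference operators}
Let $H=(\C^\times)^N$ and $\cO=\C[H]$. The group $\tW=\Z^N\rtimes\SN$ acts on $H$, with $\nu\in\Z^N$ acting by $t\mapsto Q^\nu t$. The algebra $D=\cO\rtimes\tW$ contains the shift operators $(T_if)(t)=f(t^{(i)})$ and the sign idempotent $\varepsilon\in\C[\SN]$. It is simple \cite{Mon}, hence Morita equivalent to the algebra $\varepsilon D\varepsilon$ of symmetric difference operators.

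We regard $\cA$ as the algebra of closed diagrams in a small annulus around $*$. It acts on $\Sk^\circ$ from the left and on $Z$ from the right. The generic state sum sends such a diagram to a difference operator that relates the inner tuple to the outer one. We conjugate these operators so that they act on $\Phi/\Delta$. Elements of $Z$ then act by multiplication, and the two oriented circles around $*$ act by $q^{\pm(N-1)}\sum_iT_i^{\pm1}$.

Taking commutators produces all operators $\sum_it_i^aT_i^b$, and these generate $\varepsilon D\varepsilon$. By (F3) we obtain an isomorphism $\cA\cong\varepsilon D\varepsilon$. The same calculation in a disc shows that $f\mapsto\Delta f$ identifies the right module $Z$ with $\cO\varepsilon$. Here $w\in\tW$ acts on $\cO$ from the right by $w^{-1}$.

\begin{definition}
Let $\cM=D\varepsilon\otimes_{\cA}\Sk^\circ$, so that $\varepsilon\cM=\Sk^\circ$. The \emph{$e$-twisted action} of $\tW$ on a $D$-module is obtained from the automorphism of $D$ that fixes $\cO\rtimes\SN$ and sends $T_i$ to $c_e\,t_i^{e}T_i$. The constants $c_e\in\C^\times$ are chosen in the next proof, with $c_0=1$.
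\end{definition}

\begin{proposition}\label{prop:coinv}
For the $e$-twisted action, $\Sk_N(M_{g,e})\cong H_0(\tW;\cM)$. If $e=0$, the image of $x\in\Sk^\circ$ corresponds to the class of $\Delta x$.
\end{proposition}

\begin{proof}
For $e=0$, (F4) gives $\Sk_N(M_{g,0})=Z\otimes_{\cA}\Sk^\circ=\cO\otimes_D\cM$, as claimed.

In general the solid torus is glued in by a power of the Dehn twist along the fibre. The induced automorphism of $\cA$ fixes $Z$. By the commutator rule in (F3), and with a suitable sign convention for $e$, it sends $\sum_iT_i^{\pm1}$ to $c_\pm\sum_i(t_i^eT_i)^{\pm1}$ for some constants $c_\pm$. The double commutator $[[\sum t_i,\sum T_i],\sum T_i^{-1}]$ is a nonzero multiple of $\sum t_i$, so $c_+c_-=1$. Take $c_e=c_+$.
\end{proof}

Let $\lambda$ be a partition of $N$ with $r=r(\lambda)$ parts. Let $H_\lambda\subset H$ be the subtorus on which the first $\lambda_1$ coordinates equal $z_1$, the next $\lambda_2$ equal $z_2$, and so on. Its $\tW$-translates are the \emph{strata of type $\lambda$}. The stabilizer of $H_\lambda$ acts on it through $\Z^r\rtimes W_\lambda$ with finite kernel, where $W_\lambda$ permutes the parts of equal size. Put
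\[
\delta=\prod_{i\neq j}(1-z_i/z_j)^{(g-1)\min(\lambda_i,\lambda_j)} .
\]

\begin{definition}
Let $L_\lambda\subset\C(H_\lambda)$ consist of the functions whose poles lie on the divisors $z_i=Q^cz_j$, $c\in\Z$, and have order at most $(2g-2)\min(\lambda_i,\lambda_j)$ there. Let $\cK_\lambda=\bigoplus_Y\C(Y)$, summed over the strata of type $\lambda$. Let $\cL_\lambda\subset\cK_\lambda$ be the $D$-submodule formed by the translates of $L_\lambda$.
\end{definition}

Write $\Phi_Y$ for $\Phi_t$ at the generic point $t$ of a stratum $Y$. The assignment $x\mapsto(\Phi_Y(x)/\Delta)_Y$, with value $0$ where $\Delta|_Y=0$, sends $\Sk^\circ$ to the antisymmetric part of $\prod_Y\C(Y)$. It commutes with the generators of $\cA$. On regular strata this is the calculation above, and on the other strata both sides vanish by antisymmetry. So it extends to a $D$-linear map
\[
\psi_\lambda\colon\cM\to\prod_{Y\text{ of type }\lambda}\C(Y).
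\]

Let $\cM_{\le r}$ be the $D$-submodule of elements whose support in $H$ has dimension at most $r$, and let $\gr_r\cM=\cM_{\le r}/\cM_{\le r-1}$. If $r(\lambda)=r$, then $\psi_\lambda$ induces a map $\gr_r\cM\to\cK_\lambda$. The next two sections prove the following.

\begin{theorem}\label{thm:graded}
For the $e$-twisted actions there are isomorphisms
\[
H_*(\tW;\gr_r\cM)\cong\bigoplus_{r(\lambda)=r}H_*(\Z^r;L_\lambda)^{W_\lambda},
\]
compatible with the maps from both sides to $\bigoplus_\lambda H_*(\tW;\cK_\lambda)$.
\end{theorem}

\subsection{Localization}
The stabilizer $\tW_a$ of a point $a\in H$ is finite. For a $D$-module $\cX$ we form the coinvariants
\[
E_a(\cX)=(\widehat\cO_a\otimes_{\cO}\cX)_{\tW_a}.
\]
This is an exact functor which depends only on the orbit of $a$. We call $a$ \emph{normalized} if entries in the same $Q^\Z$-coset are equal. Every orbit contains such a point. Its stabilizer lies in $\SN$, so $E_a$ is unaffected by twisting.

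\begin{lemma}\label{lem:acyclic}
If $E_a(\cX)=0$ for all $a\in H$, then $H_*(\tW;\cX)=0$. Hence a map that becomes an isomorphism under every $E_a$ is an isomorphism on homology.
\end{lemma}

\begin{proof}
We use induction on the largest dimension $k$ of the support of an element of $\cX$. Let $\cX'=\bigoplus_Y\cX_Y$ be the sum of the stalks at the generic points of all irreducible subvarieties $Y\subset H$ of dimension $k$. The kernel and cokernel of $\cX\to\cX'$ are supported in smaller dimension. It therefore suffices to show that $H_*(\tW;\cX')$ and all $E_a(\cX')$ vanish.

Let $W_Y$ be the finite group that fixes $Y$ pointwise. Since $\C$ is uncountable, some $b\in Y$ has $\tW_b=W_Y$. The stalk $\cX_b$ embeds in $\widehat\cO_b\otimes\cX$, so it has no $W_Y$-invariants. The same holds for $\cX_Y$, which is obtained from it by inverting invariant functions. As $W_Y$ is normal in the stabilizer of $Y$, Shapiro's lemma gives $H_*(\tW;\cX')=0$.

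If $a\notin Y$, then $\widehat\cO_a\otimes\cX_Y=0$. If $a\in Y$, then $W_Y\subset\tW_a$, and
\[
\widehat\cO_a\otimes_{\cO}\cX_Y=\widehat\cO_a^{W_Y}\otimes_{\cO^{W_Y}}\cX_Y
\]
has no $W_Y$-coinvariants. Thus $E_a(\cX')=0$.
\end{proof}

Now fix a normalized point $a$ and put $E=E_a(\cM)$. We give a diagrammatic description of $E$. A \emph{label} is the multiset of entries of a point of $\tW a$. It determines a maximal ideal of $Z$, and we put $P=\bigoplus_\chi\widehat Z_\chi$, summed over all labels. Multiplication by $\Delta$ identifies $P$ with $(\bigoplus_{b\in\tW a}\widehat\cO_b)\varepsilon$. So $P$ is a right $\cA$-module, with the action given by the same difference operators as on $Z$, and
\[
E=P\otimes_{\cA}\Sk^\circ .
\]

For an undotted diagram $\Gamma$, let $C_\Gamma$ be the commutative ring generated by one copy of $Z$ for each region and one invertible dot for each edge, subject to \eqref{eq:edge}. These relations make $C_\Gamma$ finite over every one of the copies of $Z$. Hence $\widehat C_\Gamma=P\otimes_ZC_\Gamma$ does not depend on the region used to form it. It is the direct sum of the completions of $C_\Gamma$ at the \emph{labelings} of $\Gamma$. A labeling assigns a label to each region so that, from the right of an edge to its left, one entry is multiplied by $Q$. Using the region of $*$ we obtain a map
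\[
\widehat C_\Gamma\to P\otimes_Z\Sk^\circ\to E .
\]
We call the images of elements of the summands \emph{labeled diagrams}. They span $E$.

\begin{lemma}\label{lem:basepoint}
The map $\widehat C_\Gamma\to E$ is unchanged when an edge is moved across $*$.
\end{lemma}

\begin{proof}
Take a small disc around $*$ that meets $\Gamma$ in one arc of this edge. We have $\widehat C_\Gamma=\widehat B\otimes_BC_\Gamma$, where $\widehat B=P\otimes_ZB$ may be formed on either side of the arc. So it suffices to consider an element of $\widehat B$ on the arc, glued to an ordinary dotted tangle outside the disc.

Apply (F4) in a collar of the disc. Since $E=P\otimes_{\cA}\Sk^\circ$, we are reduced to comparing two classes in $P$, defined by a closed diagram in a slightly larger disc with $*$ on either side of the arc. By the definition of the action on $P$, each class is the generic state sum of this diagram. The outer tuple is the generic point of a ring $\widehat\cO_b$, and the element of $\widehat B$ is evaluated on the state of the arc. This sum does not involve $*$.
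\end{proof}

Completed coefficients may therefore be placed in any region. The rings $\widehat C$ make equal sense for tangles, so we can apply skein relations inside a disc while keeping the labels outside it fixed.

\subsection{Extremal labels}
Only finitely many strata pass through $a$. Projecting onto them, we obtain from $\psi_\lambda$ a map $\widehat\psi_\lambda\colon E\to E_a(\cK_\lambda)$, which is linear over $\widehat\cO_a^{\tW_a}$.

\begin{proposition}\label{prop:local}
The map $\widehat\psi=\bigoplus_\lambda\widehat\psi_\lambda$ is an isomorphism from $E$ onto $\bigoplus_\lambda E_a(\cL_\lambda)$.
\end{proposition}

We find generators for $E$ in Lemma~\ref{lem:spread} and relations in Lemma~\ref{lem:relations}. Then we show that $\widehat\psi$ is triangular.

Each entry of a label is uniquely of the form $cQ^n$, where $c$ is an entry of $a$. The \emph{height} of the label is the sum of the exponents $n$. It goes up by one from the right of an edge to its left. Fix $k\geq N$, and call a label \emph{admissible} if all its exponents lie in $[-k,k]$. Let $E^k\subset E$ be the span of the labeled diagrams with only admissible labels. Let $E^k_{\geq h}$ be the span of those among them that have a region of height at least $h$. This is a finite filtration of $E^k$, and $E=\bigcup_kE^k$.

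\begin{lemma}\label{lem:spread}
The quotient $E^k_{\geq h}/E^k_{\geq h+1}$ is spanned by the elements $f\otimes\emptyset$, where $f\in\widehat Z_\chi$ and $\chi$ is admissible of height $h$.
\end{lemma}

\begin{proof}
We begin with a local move. Consider two adjacent strands with labels $\chi_1,\chi_0,\chi_2$ from left to right, where $\chi_0$ is lower than both of its neighbours. We call this a \emph{valley}. The two strands have opposite orientations.

Given $\chi_1$, the other two labels are selected by an idempotent, which is a polynomial in the two dots with coefficients in $\widehat Z_{\chi_1}$. A crossing of the two strands is invertible. It commutes with the dots, and hence with the idempotent, modulo morphisms that factor through the empty object. So the valley is a sum of labeled diagrams of two kinds.
\begin{itemize}
\item The strands cross and cross back, and each keeps its value throughout. The new bigon has the label $\chi_1+\chi_2-\chi_0$. This is admissible and two steps higher than $\chi_0$. If it is not a multiset, the term is absent.
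\item The strands are replaced by a cap and a cup. By (F2) these carry only dots and a coefficient in $\widehat Z_{\chi_1}$, so no new labels occur.
\end{itemize}

Now take an admissibly labeled diagram whose highest region has height $h$ and label $\chi$. By Lemma~\ref{lem:basepoint} we may assume that this region contains $*$. Choose $2g$ loops at $*$, transverse to the diagram, which cut $\Sigma$ into a disc. Along each loop the height starts and ends at $h$, changes in steps of $\pm1$, and never exceeds $h$. If the loop meets the diagram, it therefore passes through a valley. Apply the local move there.

In each resulting term, either the number of intersections with the loops drops, or it is unchanged and the sum of the heights along the loops increases. We discard terms with a region of height greater than $h$, so the process ends. The remaining diagrams lie in a disc with outer label $\chi$, and they evaluate to elements of $\widehat Z_\chi$.
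\end{proof}

Over $\widehat Z_\chi$ the polynomial $p$ factors into monic polynomials $p_{c,n}$, whose roots reduce to $cQ^n$. Let $J_\chi\subset\widehat Z_\chi$ be generated by the coefficients of the remainders of $p_{c,n+1}(Qu)$ on division by $p_{c,n}(u)$, for all $c$ and all $-k\leq n<k$. We call an admissible label \emph{extremal} if $\deg p_{c,n}\leq\deg p_{c,n+1}$ in this range.

\begin{lemma}\label{lem:relations}
If $\chi$ is admissible of height $h$, then $J_\chi\otimes\emptyset\subset E^k_{\geq h+1}$. If $\chi$ is not extremal, then $J_\chi=\widehat Z_\chi$.
\end{lemma}

\begin{proof}
Draw a counterclockwise circle of value $cQ^n$, with $n<k$, in a region labeled $\chi$. Its inner label is admissible of height $h+1$. By \eqref{eq:bubble}, the decorated versions of this circle evaluate to the sums of the residues of
\[
f(u)\,p_{c,n+1}(Qu)\,du/p_{c,n}(u),\qquad f\in\widehat Z_\chi[u],
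\]
since all the other factors are invertible modulo $p_{c,n}$. The residue pairing on $\widehat Z_\chi[u]/(p_{c,n})$ is perfect, so these elements span $J_\chi$. If $\deg p_{c,n+1}<\deg p_{c,n}$, the remainder is $p_{c,n+1}(Qu)$ itself, and its leading coefficient is a unit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
It suffices to prove the statement for each $E^k$. The strata through $a$ are the diagonal subtori $Y_\kappa$, where $\kappa$ is a set partition of $\{1,\dots,N\}$ such that $a$ is constant on its blocks. So $\bigoplus_\lambda E_a(\cL_\lambda)$ has one summand for each $\tW_a$-orbit of such partitions, namely
\[
E_\kappa=\delta^{-1}\,\widehat\cO_{Y_\kappa,a}^{\,W_\kappa}.
\]
Here $Y_\kappa$ has one coordinate $z_i$ for each block $\kappa_i$, and $W_\kappa$ permutes the blocks that have the same size and the same entry of $a$.

Let $f\in\widehat Z_\chi$. By the definition of $\psi$, the $\kappa$-component of $\widehat\psi(f\otimes\emptyset)$ is a fixed positive rational multiple of
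\begin{equation}\label{eq:value}
\sum_\nu\,(f\,d^{2-2g})(Q^\nu t),\qquad t\in Y_\kappa .
\end{equation}
The sum runs over those $\nu\in\Z^N$ which are injective on each block and for which $Q^\nu a$ has label $\chi$. The term of $\nu$ has a pole along $z_i=z_j$ of order at most $(2g-2)\,|\nu(\kappa_i)\cap\nu(\kappa_j)|$, and no other poles through $a$. So \eqref{eq:value} lies in $E_\kappa$. By Lemma~\ref{lem:spread}, $\widehat\psi$ maps $E^k$ into $\bigoplus E_\kappa$.

Suppose that $\nu$ takes values in $[-k,k]$ and is injective on each block. The height of $Q^\nu a$ is largest exactly when every block $\kappa_i$ occupies the $|\kappa_i|$ highest exponents. Call the resulting label $\chi_\kappa$. The assignment $\kappa\mapsto\chi_\kappa$ is a bijection from orbits of set partitions to extremal labels. For admissible $\chi$, the sum \eqref{eq:value} is empty unless $\chi=\chi_\kappa$ or $\chi_\kappa$ is strictly higher than $\chi$. Thus $\widehat\psi$ is filtered if we give $E_\kappa$ the height of $\chi_\kappa$. By Lemmas~\ref{lem:spread} and~\ref{lem:relations} we obtain maps
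\[
\bigoplus_\kappa\widehat Z_{\chi_\kappa}/J_{\chi_\kappa}\twoheadrightarrow E^k_{\geq h}/E^k_{\geq h+1}\longrightarrow\bigoplus_\kappa E_\kappa ,
\]
where both sums run over the orbits of height $h$. The composite is diagonal, and it remains to show that it is bijective.

For $\chi=\chi_\kappa$ all terms of \eqref{eq:value} are equal. The sets $\nu(\kappa_i)$ are nested, so $d^{2-2g}$ restricts to a unit times $\delta^{-1}$. The polynomial $p_{c,n}(u)$ restricts to $\prod(u-Q^nz_i)$, taken over the blocks with entry $c$ and size greater than $k-n$.

The ring $\widehat Z_\chi/J_\chi$ classifies the tuples of monic polynomials in which each $p_{c,n}(u)$ divides $p_{c,n+1}(Qu)$. It is therefore a power series ring. Its coordinates are the non-leading coefficients of the successive quotients and of the $p_{c,-k}$. Up to nonzero constants, these restrict to the elementary symmetric functions of the $z_i$ belonging to the blocks with a given entry and a given size. Those are coordinates on $\widehat\cO_{Y_\kappa,a}^{\,W_\kappa}$, which completes the proof.
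\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graded}]
The filtration by dimension of support commutes with base change to $\widehat\cO_a$, with restriction to the subring $\widehat\cO_a^{\tW_a}$, and with passage to direct summands. So it commutes with $E_a$. Every nonzero element of $E_a(\cL_\lambda)$ has support of dimension $r(\lambda)$. By Proposition~\ref{prop:local}, $\psi$ thus identifies $E_a(\gr_r\cM)$ with $E_a(\cL)$, where $\cL=\bigoplus_{r(\lambda)=r}\cL_\lambda$. Hence both maps in
\[
\gr_r\cM\longrightarrow\psi(\gr_r\cM)+\cL\longleftarrow\cL
\]
become isomorphisms under every $E_a$. Now apply Lemma~\ref{lem:acyclic} and Shapiro's lemma.
\end{proof}

\subsection{Polar parts}\label{sec:polar}
Fix $\lambda$ with $r$ parts, and put $\Lambda=\C[z_1^{\pm1},\dots,z_r^{\pm1}]$. For a subset $I\subset\{1,\dots,r\}$, let $\delta_I$ be the product of the factors of $\delta$ with $i,j\in I$. For a set partition $\pi$ of $\{1,\dots,r\}$ with $|\pi|$ blocks, put $\delta_\pi=\prod_{I\in\pi}\delta_I$. We write $\pi'<\pi$ for strict refinement, $\Z^\pi\subset\Z^r$ for the vectors that are constant on blocks, and $T^\nu$ for the shift $z\mapsto Q^\nu z$.

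\begin{definition}
Let $R_I$ be the algebra of Laurent polynomials of degree zero in the $z_i$, $i\in I$, modulo the elements $\delta_I/(\delta_J\delta_{I\setminus J})$ for $\emptyset\neq J\subsetneq I$. For $I=\{1,\dots,r\}$ we write $R_\lambda$. For $n\geq1$ we put
\[
b_n=\sum_{\lambda\vdash n}\dim R_\lambda^{W_\lambda}.
\]
\end{definition}

The relations can vanish simultaneously only where all $z_i$, $i\in I$, are equal. So $R_I$ is finite-dimensional, and $z_I=\sum_{i\in I}z_i$ is invertible modulo the relations. It follows that
\begin{equation}\label{eq:Vpi}
V_\pi:=\Lambda\delta_\pi^{-1}\Big/\sum_{\pi'<\pi}\Lambda\delta_{\pi'}^{-1}\;\cong\;\bigotimes_{I\in\pi}R_I[z_I^{\pm1}] .
\end{equation}
Let $\eta_\pi$ be the generic point of the subtorus on which the coordinates in each block agree. By \eqref{eq:Vpi}, the module $V_\pi$ embeds in its localization at $\eta_\pi$.

We will use the following observation twice:
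\begin{equation}\label{eq:poles}
T^\nu(\Lambda\delta_\sigma^{-1})\subset\sum_{\pi'<\pi}\Lambda_{\eta_\pi}\delta_{\pi'}^{-1}
\qquad\text{unless }\pi\leq\sigma\text{ and }\nu\in\Z^\pi .
\end{equation}
Indeed, a pole through $\eta_\pi$ comes from a pair $i,j$ that lies in one block of $\pi$, lies in one block of $\sigma$, and has $\nu_i=\nu_j$.

\begin{lemma}\label{lem:polar}
The module $L_\lambda$ has a finite filtration, stable under $\Lambda$ and $\Z^r\rtimes W_\lambda$, whose associated graded module is $\bigoplus_\pi\operatorname{Ind}_{\Z^\pi}^{\Z^r}V_\pi$.
\end{lemma}

\begin{proof}
Consider a fraction in $L_\lambda$. If the divisors in its denominator have no common point, the Nullstellensatz writes it as a sum of fractions with smaller denominators. If they have a common point, a shift turns all of them into diagonals $z_i=z_j$, because $Q$ is not a root of unity. Hence $L_\lambda=\sum_\nu T^\nu(\Lambda\delta^{-1})$.

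Let $L^m$ be the sum of all $T^\nu(\Lambda\delta_\pi^{-1})$ with $|\pi|\geq m$. There is a surjection
\[
\bigoplus_{|\pi|=m}\ \bigoplus_{\nu\in\Z^r/\Z^\pi}T^\nu V_\pi\longrightarrow L^m/L^{m+1}.
\]
Take an element of its kernel. By \eqref{eq:poles}, its component in $V_\pi$ vanishes after localization at $\eta_\pi$, and so it is zero. Shifting gives the same for the other components.
\end{proof}

The untwisted coinvariants of $\Z^\pi$ in $V_\pi$ form the part of degree zero in each block, which is $\bigotimes_{I\in\pi}R_I$. Choose a space $U_\pi\subset\Lambda\delta_\pi^{-1}$ of representatives for it, defined over $\mathbb Q$ and of degree zero in each block. For an integer $\ell\geq2$, the \emph{$\ell$-average} of a function $F(z)$ is the sum of the $F(\xi z)$ over all $r$-tuples $\xi$ of $\ell$-th roots of unity.

To \emph{specialize} finitely many identities, we take a finitely generated subring of $\C$ that contains $q^{\pm1}$, all the coefficients, and the inverses of the nonzero ones. Since $q$ is transcendental, for every large $\ell$ there is a homomorphism from this ring to $\C$ that sends $q$ to a primitive $\ell$-th root of unity. We apply such a homomorphism with $\ell$ odd.

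\begin{lemma}\label{lem:average}
Let $F_\pi\in U_\pi$. If $\sum_\pi F_\pi$ has $\ell$-average zero, then all $F_\pi$ are zero. Moreover, for the untwisted action, the map $\bigoplus_\pi U_\pi\to H_0(\Z^r;L_\lambda)$ is bijective.
\end{lemma}

\begin{proof}
Suppose that $\pi$ is a coarsest partition with $F_\pi\neq0$. The observation \eqref{eq:poles} applies equally to shifts by roots of unity. It shows that the $\ell$-average has the same image as $\ell^{|\pi|}F_\pi$ in the localization of $V_\pi$ at $\eta_\pi$. This image is nonzero.

The map to $H_0$ is onto by Lemma~\ref{lem:polar}. Suppose that $\sum F_\pi$ is a sum of differences $(T^\nu-1)G$, and specialize. The differences then have $\ell$-average zero, so all $F_\pi$ vanish.
\end{proof}

\begin{corollary}\label{cor:homology}
Let $n_I=\sum_{i\in I}\lambda_i$. Put $\mu_e(n)=|e|n$ for $e\neq0$ and $\mu_0(n)=1$. For the $e$-twisted action there is an isomorphism of $W_\lambda$-modules
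\[
H_0(\Z^r;L_\lambda)\cong\bigoplus_\pi\bigotimes_{I\in\pi}R_I^{\oplus\mu_e(n_I)} .
\]
If $e\neq0$, the higher homology vanishes.
\end{corollary}

\begin{proof}
For $e=0$ this follows from Lemmas~\ref{lem:polar} and~\ref{lem:average}. Let $e\neq0$. The generator of $\Z^\pi$ belonging to the block $I$ acts on $R_I[z_I^{\pm1}]$ by a shift followed by a nonzero multiple of $\prod_{i\in I}z_i^{e\lambda_i}$. This is an automorphism of degree $en_I$. So $V_\pi$ is a free $\Z^\pi$-module, generated by the degrees $0,\dots,|e|n_I-1$ in each block. Now use Lemma~\ref{lem:polar}.
\end{proof}

To sum over $\lambda$ we use the exponential principle. Given a $W_\lambda$-module $A_\lambda$ for every nonempty partition $\lambda$, we have
\begin{equation}\label{eq:exp}
\bigoplus_\lambda\Big(\bigoplus_\pi\bigotimes_{I\in\pi}A_{\lambda|_I}\Big)^{W_\lambda}\cong\Sym\Big(\bigoplus_{\lambda\neq\emptyset}A_\lambda^{W_\lambda}\Big),
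\end{equation}
compatibly with the grading by $|\lambda|$. Indeed, a $W_\lambda$-orbit of set partitions is the same as a multiset of nonempty partitions with union $\lambda$.

\begin{lemma}\label{lem:kac}
We have $b_n=A_{g,n}(1)$.
\end{lemma}

\begin{proof}
Let $\langle\lambda,\lambda\rangle=\sum_{i,j}\min(\lambda_i,\lambda_j)$, and let $m_n(\lambda)$ be the number of parts equal to $n$. Hua's formula \cite{Hua} reads
\[
\sum_\lambda\frac{v^{(g-1)\langle\lambda,\lambda\rangle}\,s^{|\lambda|}}{\prod_n\prod_{j=1}^{m_n(\lambda)}(1-v^{-j})}
=\Exp\Big(\frac{1}{v-1}\sum_{n\geq1}A_{g,n}(v)s^n\Big).
\]
Let $\bar\delta$ be obtained from $\delta$ by replacing $1-z_i/z_j$ with $u_i-u_j$. Give each $u_i$ the weight $v^{-1}$. After substituting $v^{1-g}s$ for $s$, the term of $\lambda$ on the left is $s^{|\lambda|}$ times the Hilbert series of $(\C[u_1,\dots,u_r]\bar\delta^{-1})^{W_\lambda}$.

The substitution $z_i=\exp(u_i)$ identifies $R_I$ equivariantly with its additive version, which is graded. The proof of Lemma~\ref{lem:polar}, without shifts, gives a filtration of $\C[u_1,\dots,u_r]\bar\delta^{-1}$ with associated graded module
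\[
\bigoplus_\pi\bigotimes_{I\in\pi}\bar\delta_I^{-1}R_I\Big[\sum_{i\in I}u_i\Big].
\]
By \eqref{eq:exp}, the rescaled series equals $\Exp\big(\sum_nh_n(v)s^n/(1-v^{-1})\big)$, where the Laurent polynomial $h_n$ is the Hilbert series of $\bigoplus_{\lambda\vdash n}\bar\delta^{-1}R_\lambda^{W_\lambda}$. Hence $A_{g,n}(v)=v^{n(g-1)+1}h_n(v)$, and we set $v=1$.
\end{proof}

\begin{example}
We have $R_{(2)}=\C$ and $R_{(1,1)}=\C[u]/(u^{2g-2})$, where $W_{(1,1)}$ acts by $u\mapsto-u$. Thus $b_2=1+(g-1)=g$.
\end{example}

\subsection{The dimension formula}
It remains to show that no cancellation occurs between the modules $\gr_r\cM$. For $e=0$ these have higher homology, and we use the state sums at roots of unity.

\begin{proposition}\label{prop:additive}
For every $e$ we have $\dim\Sk_N(M_{g,e})=\sum_r\dim H_0(\tW;\gr_r\cM)$.
\end{proposition}

\begin{proof}
For $e\neq0$, the groups $H_1(\tW;\gr_r\cM)$ vanish by Theorem~\ref{thm:graded} and Corollary~\ref{cor:homology}. The claim then follows from Proposition~\ref{prop:coinv}.

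Let $e=0$. The images of the $H_0(\tW;\cM_{\le r})$ filter the skein module, and $H_0(\tW;\gr_r\cM)$ maps onto the $r$-th quotient. Every class in $H_0(\tW;\cM_{\le r})=Z\otimes_{\cA}\varepsilon\cM_{\le r}$ is represented by a skein $x\in\varepsilon\cM_{\le r}\subset\Sk^\circ$. Suppose that $x$ vanishes in $\Sk_N(\Sigma\times\Ss^1)$. We must show that its class in $H_0(\tW;\gr_r\cM)$ is zero.

Fix $\lambda$ with $r$ parts. Up to a positive factor, the image of this class in $H_0(\Z^r;\C(H_\lambda))^{W_\lambda}$ is represented by
\[
F(t)=\sum_{\nu\in\Z^N/\Z^r}\Phi_{Q^\nu t}(x),\qquad t\in H_\lambda .
\]
Here we have chosen coset representatives. The sum is finite because the support of $x$ has dimension at most $r$. By Theorem~\ref{thm:graded} and Lemma~\ref{lem:average}, we can write $F$ as $\sum_\pi F_\pi$ plus a sum of differences $(T^\nu-1)G$ of rational functions, where the $F_\pi\in U_\pi$ represent the $\lambda$-component of the class.

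Specialize this identity, together with an expression of $x$ as a combination of defining relations of $\Sk_N(\Sigma\times\Ss^1)$. For the generic point $t$ of $H_\lambda$, Lemma~\ref{lem:restricted} gives
\begin{equation}\label{eq:zero}
\sum_{\nu\in(\Z/\ell)^N}\Phi_{Q^\nu t}(x)=0 .
\end{equation}
We claim that for large $\ell$ the left side is the $\ell$-average of $F$.

Suppose that each diagram in $x$ has at most $n$ regions, and take $\ell>2nN+1$. A state with tuple $t'$ at $*$ involves only tuples $Q^\gamma t'$ with $|\gamma_i|\leq n$. So the set of regular states depends only on the relations $t'_i=Q^ct'_j$ with $|c|\leq2n$. By the bound on $\ell$, the exponents in these relations add up to zero around every cycle. Thus the relations define a stratum $Y$ for generic $q$, and $\Phi_{t'}(x)$ is the specialization of $\Phi_Y(x)$ at $t'$.

Now take $t'=Q^\nu t$. If $\dim Y>r$, then $\Phi_Y(x)=0$. Otherwise $Y$ is a $\Z^N$-translate of $H_\lambda$, and $t'$ is one of the $\ell^r$ shifts of $t$ that lie on it. The same argument at generic $q$ shows that every translate which contributes to $F$ is cut out by relations with $|c|\leq2n$. This proves the claim.

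By \eqref{eq:zero}, the $\ell$-average of $\sum_\pi F_\pi$ is zero. So all $F_\pi$ vanish by Lemma~\ref{lem:average}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:additive}, Theorem~\ref{thm:graded} and Corollary~\ref{cor:homology} give
\[
\dim\Sk_N(M_{g,e})=\sum_{\lambda\vdash N}\dim\Big(\bigoplus_\pi\bigotimes_{I\in\pi}R_I^{\oplus\mu_e(n_I)}\Big)^{W_\lambda}.
\]
By \eqref{eq:exp}, this is the dimension in degree $N$ of a polynomial algebra with $\mu_e(n)\,b_n$ generators in each degree $n$. Lemma~\ref{lem:kac} identifies $b_n$ with $A_{g,n}(1)$.
\end{proof}

\end{document}
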